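\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem*{Thm*}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Fact}[Thm]{Fact}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\renewcommand\ge{\geqslant}
\renewcommand\le{\leqslant}
\def\C{{\mathbb C}} \def\Q{{\mathbb Q}} \def\Z{{\mathbb Z}} \def\P{{\mathbb P}}
\def\e{\varepsilon}
\def\cW{{\mathcal W}} \def\cM{{\mathcal M}}
\def\norm#1{\left\Vert #1\right\Vert}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\bez}{bez}

\begin{document}

\title{Algebraic points of bounded height and the B\'ezout bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that the algebraic points of degree at most $g$ and
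  logarithmic height at most $h$ on an irreducible variety of large
  degree lie on a hypersurface not containing the variety. The degree
  of this hypersurface exceeds the degree of the equations of the
  variety only by a factor polynomial in $gh$. We deduce that if
  $Z\subset\P^n$ is cut out by equations of degree $d$, then its points
  of degree at most $g$ and height at most $h$ are covered by
  subvarieties of $Z$ of degree $\poly_n(gh)$, and that those of
  dimension $j$ have total degree at most $\poly_n(gh)\,d^{n-j}$. Thus
  B\'ezout's bound, which is optimal here, governs these points even
  when $Z$ has positive dimension.

  For rational points this gives the determinant method with the
  optimal dependence on the degree, up to a power of the logarithmic
  height, in every dimension and codimension. The proof uses neither
  parametrizations nor reduction modulo primes. It plays the growth of
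  the Hilbert function in low degrees against its growth in high
  degrees.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

We begin with the interpolation theorem that Binyamini and Novikov
derived from their theory of complex cells, and with the question of
how such theorems really depend on the degree. We then state our two
main theorems and their consequences for rational points. The section
closes with an account of what is borrowed from earlier work and what
is left open.

\subsection{Interpolation by hypersurfaces}

\subsubsection{The determinant method}

We fix an embedding $\bar\Q\subset\C$. Varieties are closed subsets of
$\P^n=\P^n(\C)$, with no restriction on the field of definition unless
one is stated. For $g,h\ge1$ we write $X(g,h)$ for the finite set of
algebraic points of $X$ whose degree over $\Q$ is at most $g$ and whose
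absolute logarithmic Weil height is at most $h$. For $H\ge3$ we put
$X(\Q,H):=X(1,\log H)$.

The method of Bombieri and Pila \cite{bp} and Heath-Brown \cite{hb}
places $X(\Q,H)$ on auxiliary hypersurfaces that do not contain $X$.
Using complex cells, Binyamini and Novikov made the result polynomial
in the degree of $X$.

\begin{Thm*}[{\cite[Theorem~6]{bn}}]
  Let $X\subset\P^n$ be irreducible of dimension $m\ge1$ and degree
  $D$. Then $X(\Q,H)$ is contained in
  $\poly_n(D,\log H)\cdot H^{(m+1)D^{-1/m}}$ hypersurfaces of degree
  $\poly_n(D)\cdot\log H$, none of which contains $X$.
\end{Thm*}

Once $D\ge(\log H)^m$ the power of $H$ is bounded, and what matters is
the power of $D$. Building on Salberger \cite{sal} and Walsh
\cite{walsh}, Castryck, Cluckers, Dittmann and Nguyen \cite{ccdn}
obtained a single auxiliary hypersurface, with a factor $D^{4-1/m}$ in
its degree when $X$ is a hypersurface. Salberger asked for the optimal
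dependence on the degree in the case of curves. Binyamini, Cluckers and
Novikov \cite{bcn} answered with the bound
\begin{equation}\label{eq:bcn}
  \#X(\Q,H)\le\poly(\log H)\cdot D^2H^{2/D}
\end{equation}
for plane curves, and Binyamini, Cluckers and Kato \cite{bck} extended
it to global fields. Both papers derive dimension growth bounds
quadratic in the degree. See \cite{bpw} for a recent survey.

\subsubsection{The interpolation theorem}

In higher codimension the relevant quantity is the degree of the
equations rather than the degree of the variety.

\begin{Def}\label{def:delta}
  For an irreducible $X\subset\P^n$, let $\delta(X)$ be the least
  positive integer $\delta$ such that $X$ is an irreducible component
  of the zero set of a family of forms of degree at most $\delta$.
\end{Def}

If $X$ has dimension $m$ and degree $D$ then
$\delta(X)\le D\le\delta(X)^{n-m}$. Our first result is the following.

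\begin{Thm}[Interpolation theorem]\label{thm:it}
  There is a constant $c_n>1$ with the following property. Let
  $X\subset\P^n$ be irreducible of dimension $m\ge1$ and degree
  \begin{equation}\label{eq:threshold}
    D\ge c_n\,g^2(gh)^m .
  \end{equation}
  Then $X(g,h)$ is contained in a hypersurface of degree at most
  $\poly_n(gh)\cdot\delta(X)$ that does not contain $X$.
\end{Thm}

The exponent $1$ of $\delta(X)$ in the conclusion and the exponent $m$
of $h$ in~\eqref{eq:threshold} are both optimal, see
\S\ref{sec:sharp}. The polynomial dependence on $g$ is of the kind
found in the strong form of Wilkie's conjecture \cite{bnz}. The points
being interpolated need not lie in any common number field of small
degree.

\subsection{Covering at the B\'ezout bound}

For a finite family $\cW$ of irreducible varieties and $d\ge1$ set
\begin{equation}\label{eq:bez}
  \bez_d(\cW):=\sum_{W\in\cW}\deg W\cdot d^{\dim W}.
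\end{equation}
For an algebraic set $Z$ we write $\bez_d(Z)$ for the sum over its
irreducible components. One form of B\'ezout's theorem says that
$\bez_d(Z)\le d^n$ whenever $Z\subset\P^n$ is the zero set of forms of
degree at most $d$. Our second result says that the points of $Z(g,h)$
can be confined to subvarieties of low degree at almost no cost in this
inequality.

\begin{Thm}[Covering theorem]\label{thm:cover}
  Let $Z\subset\P^n$ be the zero set of a family of forms of degree at
  most $d$. There is a finite family $\cW$ of irreducible subvarieties
  of $Z$ covering $Z(g,h)$ such that
  \[
    \deg W<c_n\,g^2(gh)^{\dim W}\quad\text{for all }W\in\cW,
    \qquad
    \bez_d(\cW)\le\poly_n(gh)\cdot\bez_d(Z).
  \]
  In particular the members of dimension $j$ have total degree at most
  $\poly_n(gh)\,d^{n-j}$. All but $\poly_n(gh)\,d^n$ points of $Z(g,h)$
  lie on positive-dimensional subvarieties of $Z$ of degree less than
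  $c_n(gh)^{n+2}$.
\end{Thm}

One may read Theorem~\ref{thm:cover} as an algebraic counterpart of
Wilkie's conjecture. Subvarieties of low degree play the role of the
algebraic part, and the dependence on the complexity is sharp. For
$g=1$, iterating \cite[Theorem~6]{bn} gives such a cover with
$\poly_n(d)$ in place of $d^n$.

\subsection{Applications in diophantine geometry}

\subsubsection{Rational points in every degree}

For rational points the hypothesis~\eqref{eq:threshold} can be dropped.

\begin{Thm}\label{thm:rational}
  Let $X\subset\P^n$ be irreducible and defined over $\Q$, of dimension
  $m\ge1$ and degree $D\ge2$. Then $X(\Q,H)$ is contained in a
  hypersurface of degree at most
  \[
    \poly_n(\log H)\cdot\delta(X)\cdot H^{(m+1)/(mD^{1/m})}
  \]
  that does not contain $X$.
\end{Thm}

\subsubsection{Curves}

B\'ezout's theorem turns Theorems~\ref{thm:it} and~\ref{thm:rational}
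into point counts.

\begin{Cor}\label{cor:curves}
  Let $X\subset\P^n$ be an irreducible curve of degree $D\ge2$. If
  $D\ge c_ng^3h$ then $\#X(g,h)\le\poly_n(gh)\cdot D\,\delta(X)$. If
  $X$ is defined over $\Q$ then, for every $D$,
  \[
    \#X(\Q,H)\le\poly_n(\log H)\cdot D\,\delta(X)\,H^{2/D}.
  \]
\end{Cor}

For plane curves the second bound is~\eqref{eq:bcn}. For a complete
intersection of equal degrees it replaces $D^2$ by $D^{n/(n-1)}$.

\subsubsection{Subvarieties of bounded degree}

At the cost of a factor $H^\e$, the covering varieties can be taken of
bounded degree.

\begin{Thm}\label{thm:eps}
  For every $\e>0$ there is $E=E(n,\e)$ such that, for $Z$ and $d$ as
  in Theorem~\ref{thm:cover}, the set $Z(\Q,H)$ is covered by a family
  $\cW$ of irreducible subvarieties of $Z$ of degree at most $E$ with
  $\bez_d(\cW)=O_{n,\e}(H^\e)\cdot\bez_d(Z)$.
\end{Thm}

The Schwartz--Zippel lemma allows a polynomial of degree $d$ to have
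$O_n(dH^{n-1})$ integer zeros in $[-H,H]^n$. Theorem~\ref{thm:eps}
gives an inverse statement at each intermediate order of magnitude.

\begin{Cor}\label{cor:sz}
  Let $f\in\C[x_1,\ldots,x_n]$ have degree $d$ with $1\le d\le H$, and
  let $0\le r<n$. Suppose that $f$ vanishes on no irreducible
  subvariety of $\C^n$ of dimension greater than $r$ and degree at most
  $E(n,\e)$. Then $f$ has $O_{n,\e}(d^{\,n-r}H^{r+\e})$ integer zeros
  in $[-H,H]^n$.
\end{Cor}

\subsection{Relation to earlier work}

\subsubsection{Borrowed ideas}

The closest precedent is \cite{bck}. There the points of high
multiplicity on the reductions of a variety modulo primes are shown to
lie on a hypersurface of low degree, and the other points are handled
by the $p$-adic determinant method. Our division of the points into two
kinds follows that idea. For hypersurfaces and $g=1$ we expect that
their argument can be adapted to give Theorem~\ref{thm:it}. To our
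knowledge, the dependence on $\delta(X)$ in arbitrary codimension, its
combination with polynomial dependence on $g$, and
Theorem~\ref{thm:cover} are new.

The invariant $\delta(X)$, its use together with the Hilbert function
bounds of \cite{chardin,cp}, and the shape of Theorem~\ref{thm:cover}
come from the work of Amoroso and Viada \cite{av} on small points in
tori. Replacing the interpolation determinant by the box principle, in
order to treat algebraic points, follows Wilkie \cite{wilkie} and
Habegger \cite{habegger}.

\subsubsection{What is not proved}

Our results bring one application of \cite{bn} to its optimal form in
the degree, and they fall short of the central problems about these
counts. We do not improve any exponent of $H$. We do not remove the
power of $\log H$, which as far as we know is open even
in~\eqref{eq:bcn}. The polynomials in $gh$ that we obtain are far from
optimal, and we do not know the right power of $g$
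in~\eqref{eq:threshold}.

\subsection{A remark on asymptotic notations}

As in \cite{bn}, $\poly_n(\cdot)$ stands for a polynomial with positive
coefficients depending only on $n$, and $O_n(\cdot)$ has a constant
depending only on $n$. Both may change from one occurrence to the next.
No constant depends on the coefficients of the equations of $X$ or $Z$.
Throughout we abbreviate $\lambda:=gh$.

\section{Hilbert functions and degenerate sets}

From here to the end of \S\ref{sec:proof-it}, $X\subset\P^n$ is a fixed
irreducible variety of dimension $m\ge1$ and degree $D\ge2$, so that
$m<n$. We write $\delta:=\delta(X)$ and assume, as we may, that $g$ is
an integer.

\subsection{Hilbert functions}

Let $s_j:=\Hilb_X(j)$ be the dimension of the space of forms of degree
$j$ modulo those vanishing on $X$. Trivially $s_j\le(j+1)^n$. We need
three further estimates.

\begin{Fact}\label{fact:hilbert}
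  The following hold.
  \begin{enumerate}
  \item $s_j\le D\binom{j+m}m$ for $j\ge1$.
  \item $s_j\ge D\binom{j-\mu+m}m$ for $j>\mu:=(n-m)(\delta-1)$.
  \item $s_j\ge\binom{j+m+1}{m+1}$ for $j<D$.
  \end{enumerate}
\end{Fact}

Part (1) is the theorem of Chardin \cite{chardin}. Part (2) is due to
Chardin and Philippon \cite[Corollaire~3]{cp}; see \cite{av} for this
formulation. For (3), note that a generic linear projection maps $X$
onto an irreducible hypersurface of degree $D$ in $\P^{m+1}$, on which
no nonzero form of smaller degree vanishes.

We fix once and for all
\begin{equation}\label{eq:k}
  k:=2n\delta,\qquad\text{so that}\qquad s_k\ge D\,(k/2)^m/m!
\end{equation}
by part (2).

\subsection{Degenerate sets}

For $x\in X(g,h)$ we fix a representative $\hat x\in\C^{n+1}$ by
dividing by a coordinate of largest modulus. Thus $\hat x$ has
coordinates in $\Q(x)$ and maximum norm $1$. For a form $P$ we write
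$P(x)$ for $P(\hat x)$.

For each $j$ choose a set $\cM_j$ of monomials of degree $j$ that is a
basis modulo the forms vanishing on $X$. Let $v_j(x)\in\C^{s_j}$ be the
vector of their values at $x$. With the standard Hermitian norm we have
$\norm{v_j(x)}\le\sqrt{s_j}$.

\begin{Def}\label{def:degenerate}
  A set $T\subset X(g,h)$ is \emph{$j$-degenerate} if some form of
  degree $j$ vanishes on $T$ but not identically on $X$. Equivalently,
  $v_j(T)$ does not span $\C^{s_j}$.
\end{Def}

\subsection{Approximate bases}

The next lemma is a form of the classical choice of interpolation
nodes by maximizing a determinant.

\begin{Lem}\label{lem:basis}
  Let $T$ be a finite set, $v:T\to\C^s$ a map and $\e>0$. There is a
  subset $B\subset T$ with the following properties.
  \begin{enumerate}
  \item For each $b\in B$ there is a linear functional $\phi_b$ of norm
    one with $|\phi_b(v(b))|\ge\e$ and $\phi_b(v(b'))=0$ for all
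    $b'\in B\setminus\{b\}$.
  \item For each $x\in T$ one can write $v(x)=\sum_{b\in B}c_bv(b)+w$
    with $|c_b|\le1$ and $\norm w\le\e$.
  \end{enumerate}
\end{Lem}
\begin{proof}
  Choose $B$ maximizing $\e^{-\#B}\norm{\bigwedge_{b\in B}v(b)}$. The
  value for the empty set is $1$, so the vectors $v(b)$ are linearly
  independent. Comparing $B$ with $B\setminus\{b\}$ shows that $v(b)$
  has distance at least $\e$ from the span of the others, which is (1).

  Part (2) is trivial for $x\in B$. For $x\notin B$ write
  $v(x)=\sum c_bv(b)+w$ with $w$ orthogonal to all $v(b)$. Adjoining
  $x$ to $B$ multiplies the norm of the wedge product by $\norm w$.
  Exchanging $b$ for $x$ multiplies it by at least $|c_b|$. Maximality
  gives (2).
\end{proof}

We call such a set $B$ an \emph{$\e$-basis} of $T$ for $v$. By (1) we
have $\#B\le s$, and the wedge product of any $u$ of the vectors $v(b)$
has norm at least $\e^u$.

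\subsection{Overview of the proof of the interpolation theorem}

A real hypersurface of degree $D$ in $\P^n$ can have on the order of
$D^n$ connected components. An argument that spends one auxiliary
hypersurface on each chart of a parametrization therefore cannot prove
Theorem~\ref{thm:it}. We use instead the two regimes in
Fact~\ref{fact:hilbert}. From degree $k$ on, multiplying the degree by
$A$ multiplies the Hilbert function by $O_n(A^m)$. In a low degree
$\kappa<D$ the Hilbert function is at least of order $\kappa^{m+1}$.

For arithmetic reasons, a set that is not $k$-degenerate supports a
definite fraction of the forms of degree $k$, with quantitative
control. Suppose that several such sets are separated by forms of
degree $\kappa$. Multiplying by high powers of the separating forms
produces many linearly independent forms on $X$. The first regime then
limits the number of sets to $O_n(g(\lambda\kappa)^m)$. By the second
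regime this is a small fraction of $s_\kappa$ when $\kappa$ is large.

We now split the points into $\poly_n(\lambda)$ clusters and discard
the $k$-degenerate ones. The points that remain are mapped by
$v_\kappa$ close to a subspace of small dimension. We renormalize and
repeat. After $\poly_n(\lambda)$ rounds the remaining points are so
close to such a subspace that they are $\kappa$-degenerate.

\section{The principal lemmas}

\subsection{The arithmetic lemma}

We recall Liouville's inequality, a consequence of the product formula.
If $P$ is a form of degree $j$ with integer coefficients whose absolute
values sum to at most $A$, and $x\in X(g,h)$, then
\begin{equation}\label{eq:liouville}
  P(x)=0\qquad\text{or}\qquad|P(x)|\ge(A\exp(jh))^{-g}.
\end{equation}

\begin{Lem}[Arithmetic lemma]\label{lem:arith}
  There is a constant $a=a(n)$ such that the following holds for all
  $j\ge1$, with $\e_j:=\exp(-a\lambda j)$. If $T\subset X(g,h)$ is not
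  $j$-degenerate, then every $\e_j$-basis of $T$ for $v_j$ has more
  than $s_j/(10g)$ elements.
\end{Lem}
\begin{proof}
  Put $s:=s_j$ and $Q:=\lceil8s\exp(jh)\rceil$. Since
  $\log Q=O_n(jh)$, we can choose $a$ so that $\e_j\le Q^{-2g-2}$.
  Suppose that $B$ is an $\e_j$-basis with $\#B\le s/(10g)$.

  For $c\in\Z^s$ let $P_c$ be the corresponding combination of the
  monomials in $\cM_j$. If $c\in\{0,\ldots,Q\}^s$, then the real and
  imaginary parts of the numbers $P_c(b)$, $b\in B$, lie in $[-sQ,sQ]$.
  Divide this interval into at most $Q^{2g+3}$ intervals of length at
  most $Q^{-2g-1}$. We have
  \[
    Q^{(4g+6)\#B}\le Q^s<(Q+1)^s .
  \]
  By the box principle there is therefore a nonzero $c\in\Z^s$, with
  entries of modulus at most $Q$, such that $|P_c(b)|\le2Q^{-2g-1}$ for
  all $b\in B$. By Lemma~\ref{lem:basis}(2), every $x\in T$ satisfies
  \[
    |P_c(x)|\le2sQ^{-2g-1}+\sqrt s\,Q\,\e_j\le3sQ^{-2g-1}<Q^{-2g}
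    \le(sQ\exp(jh))^{-g}.
  \]
  By~\eqref{eq:liouville}, $P_c$ vanishes on $T$. It does not vanish
  identically on $X$, because $c\ne0$. So $T$ is $j$-degenerate, a
  contradiction.
\end{proof}

\subsection{The separation lemma}

This lemma replaces the count of charts. The degree $D$ cancels from
its conclusion.

\begin{Lem}[Separation lemma]\label{lem:sep}
  There is a constant $\beta=\beta(n)\ge1$ with the following property.
  Let $1\le\kappa<D$, $\eta>0$ and $N\le s_\kappa$. Let
  $T_1,\ldots,T_N\subset X(g,h)$ be sets that are not $k$-degenerate,
  and let $L_1,\ldots,L_N$ be forms of degree $\kappa$ such that
  \[
    |L_i|\ge3\eta\ \text{ on }T_i,\qquad
    |L_i|\le\eta\ \text{ on }T_{i'}\ \text{ for }i'\ne i .
  \]
  Then $N\le\beta g(\lambda\kappa)^m$.
\end{Lem}
\begin{proof}
  The sets $T_i$ are pairwise disjoint. Let $B_i$ be an $\e_k$-basis of
  $T_i$ for $v_k$. By Lemma~\ref{lem:arith},
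  \[
    s_k/(10g)<\#B_i\le s_k .
  \]
  For $x\in B_i$, Lemma~\ref{lem:basis}(1) provides a form $P_x$ of
  degree $k$ that vanishes on $B_i\setminus\{x\}$ and satisfies
  $|P_x(x)|\ge\e_k$ and $|P_x|\le\sqrt{s_k}$ on $X(g,h)$.

  We have $N\le(\kappa+1)^n\le D^n\le\delta^{n^2}$ and
  $s_k\le(k+1)^n$. Hence there is a positive integer $J=O_n(\lambda k)$
  with
  \begin{equation}\label{eq:J}
    3^J\e_k>Ns_k^{3/2}.
  \end{equation}
  For $x\in B_i$ put $F_x:=P_xL_i^J$, a form of degree $k+\kappa J$.
  Consider the square matrix $(F_x(y))$, with $x$ and $y$ running over
  $B_1\cup\cdots\cup B_N$. In the row of $x\in B_i$:
  \begin{itemize}
  \item the diagonal entry has modulus at least $\e_k(3\eta)^J$;
  \item the other entries with $y\in B_i$ vanish;
  \item there are at most $Ns_k$ further entries, each of modulus at
    most $\sqrt{s_k}\,\eta^J$.
  \end{itemize}
  By~\eqref{eq:J} the matrix is strictly diagonally dominant, hence
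  invertible. The forms $F_x$ are thus linearly independent modulo the
  forms vanishing on $X$. By Fact~\ref{fact:hilbert}(1),
  \[
    \frac{Ns_k}{10g}\le s_{k+\kappa J}
    \le\frac{D\,(k+\kappa J+m)^m}{m!}
    \le\frac{D\,(C\lambda\kappa k)^m}{m!}
  \]
  for some $C=C(n)\ge1$. Inserting~\eqref{eq:k} gives
  $N\le10g(2C\lambda\kappa)^m$.
\end{proof}

\subsection{The clustering lemma}

We need a bound for covering numbers that involves neither the
dimension of the target nor the size of the coefficients.

\begin{Lem}[Clustering lemma]\label{lem:cluster}
  Let $\Phi:\C^{n+1}\to\C^s$ be a polynomial map of degree at most
  $\kappa$, where $\kappa\ge1$. Let $A\subset\C^{n+1}$ be a finite set
  on which $\norm\Phi\le R$, and let $\eta>0$. Then $A$ can be
  partitioned into at most $\kappa^{n+1}(1+4R/\eta)^{2n+2}$ subsets,
  each with image of diameter at most $\eta$.
\end{Lem}
\begin{proof}
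  Let $Y$ be the Zariski closure of the image of $\Phi$, and let
  $r\le n+1$ be its dimension. We may assume $r\ge1$. A generic affine
  subspace of codimension $r$ meets $Y$ in $\deg Y$ points of the
  image. Its preimage has at most $\kappa^r$ irreducible components by
  B\'ezout's theorem, so $\deg Y\le\kappa^r$.

  Let $\omega$ be the volume of the unit ball in $\C^r$. The
  $2r$-dimensional volume of $Y$ in an open ball of radius $\tau$ is at
  most $\deg Y\cdot\omega\tau^{2r}$. It is at least $\omega\tau^{2r}$
  if the center lies on $Y$. Both facts follow from Lelong's
  monotonicity formula, see \cite{chirka}.

  Take a maximal subset of $\Phi(A)$ with mutual distances at least
  $\eta/2$. The open balls of radius $\eta/4$ around its points are
  disjoint and lie in the ball of radius $R+\eta/4$ around the origin.
  So there are at most $\deg Y\cdot(1+4R/\eta)^{2r}$ of them. Group the
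  points of $A$ according to a nearest center.
\end{proof}

\section{Proofs of the interpolation and covering theorems}

\subsection{Proof of the interpolation theorem (Theorem~\ref{thm:it})}
\label{sec:proof-it}

\subsubsection{Choice of the low degree}

With $\beta$ as in Lemma~\ref{lem:sep}, set
\[
  \kappa:=\lceil40\beta\,n!\,g^2\lambda^m\rceil,\qquad
  t:=\lceil\beta g(\lambda\kappa)^m\rceil,\qquad
  s:=s_\kappa,\qquad c_n:=40\beta\,n!+2 .
\]
Then~\eqref{eq:threshold} gives $\kappa<D$, and $\kappa,t,s$ are all
$\poly_n(\lambda)$. By Fact~\ref{fact:hilbert}(3) and $m+1\le n$,
\begin{equation}\label{eq:room}
  20gt\le40\beta g^2\lambda^m\kappa^m\le\kappa^{m+1}/n!\le s .
\end{equation}
Write $v:=v_\kappa$. For $S\subset X(g,h)$ define
\begin{equation}\label{eq:vol}
  \vol(S):=\max_{x_1,\ldots,x_{2t}\in S}
  \norm{v(x_1)\wedge\cdots\wedge v(x_{2t})},
\end{equation}
with $\vol(\emptyset):=0$. Clearly $\vol(S)\le s^t$. If $S$ is not
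$\kappa$-degenerate, then by Lemma~\ref{lem:arith} and~\eqref{eq:room}
an $\e_\kappa$-basis of $S$ has more than $2t$ elements. Therefore
\begin{equation}\label{eq:vol-lower}
  \vol(S)\ge\e_\kappa^{2t}\qquad
  \text{unless $S$ is $\kappa$-degenerate.}
\end{equation}

\subsubsection{The contraction step}

\begin{Prop}\label{prop:contract}
  Suppose that $S\subset X(g,h)$ is not $\kappa$-degenerate. Then there
  is $S'\subset S$ such that $\vol(S')\le3^{-t}\vol(S)$ and
  $S\setminus S'$ is a union of $\poly_n(\lambda)$ sets that are
  $k$-degenerate.
\end{Prop}
\begin{proof}
  The vectors $v(x)$, $x\in S$, span $\C^s$. Choose
  $z_1,\ldots,z_s\in S$ maximizing $|\det(v(z_1),\ldots,v(z_s))|$, and
  define $\Phi=(\Phi_1,\ldots,\Phi_s)$ by
  \begin{equation}\label{eq:Phi}
    v(x)=\sum_{l=1}^s\Phi_l(x)\,v(z_l).
  \end{equation}
  Each $\Phi_l$ is a form of degree $\kappa$. By Cramer's rule
  $|\Phi_l|\le1$ on $S$.

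  Put $\eta:=1/(48s^{3/2})$. Apply Lemma~\ref{lem:cluster} to the
  representatives $\hat x$, $x\in S$, with $R=\sqrt s$. This partitions
  $S$ into $\poly_n(\lambda)$ \emph{clusters}, each with $\Phi$-image
  of diameter at most $\eta$. Let $S'$ be the union of the clusters
  that are not $k$-degenerate. It remains to bound $\vol(S')$.

  Let $\{y_1,\ldots,y_N\}$ be a $4\eta$-basis of $S'$ for $\Phi$. Then
  $N\le s$. Let $T_i$ be the cluster of $y_i$, and let
  $L_i:=\phi_{y_i}\circ\Phi$, a form of degree $\kappa$. We have
  $|L_i(y_i)|\ge4\eta$ and $L_i(y_{i'})=0$ for $i'\ne i$. Since
  $\phi_{y_i}$ has norm one, $L_i$ varies by at most $\eta$ on each
  cluster. The hypotheses of Lemma~\ref{lem:sep} hold, and so $N\le t$.

  For $y\in S'$, Lemma~\ref{lem:basis}(2) gives
  $\Phi(y)=\sum c_i\Phi(y_i)+w$ with $|c_i|\le1$ and $\norm w\le4\eta$.
  By~\eqref{eq:Phi} this reads $v(y)=p(y)+q(y)$, where
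  \begin{align*}
    p(y)&=\sum_{i=1}^Nc_iv(y_i), & \sum_i|c_i|&\le t,\\
    q(y)&=\sum_{l=1}^sw_lv(z_l), & \sum_l|w_l|&\le4\eta\sqrt s=\frac1{12s}.
  \end{align*}
  Expand a wedge product of $2t$ vectors $v(y)$, $y\in S'$, into $4^t$
  terms accordingly. All the vectors $p(y)$ lie in one subspace of
  dimension at most $t$, so a term with more than $t$ factors $p(y)$
  vanishes. The points $y_i$ and $z_l$ belong to $S$, and $t\le s$.
  Hence a term with $r\le t$ factors $p(y)$ has norm at most
  \[
    t^r(12s)^{-(2t-r)}\vol(S)\le(t/12s)^t\vol(S)\le12^{-t}\vol(S).
  \]
  Summing the terms gives $\vol(S')\le3^{-t}\vol(S)$.
\end{proof}

\subsubsection{Conclusion}

Put $S_0:=X(g,h)$. As long as $S_i$ is not $\kappa$-degenerate, let
$S_{i+1}:=S_i'$ be given by Proposition~\ref{prop:contract}. For every
such $i$, \eqref{eq:vol-lower} gives
\[
  \e_\kappa^{2t}\le\vol(S_i)\le3^{-ti}s^t,
  \qquad\text{that is,}\qquad 3^i\le s\exp(2a\lambda\kappa).
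\]
The process therefore stops after $\poly_n(\lambda)$ steps. Thus
$X(g,h)$ is the union of one $\kappa$-degenerate set and
$\poly_n(\lambda)$ sets that are $k$-degenerate.

The product of the corresponding forms vanishes on $X(g,h)$. It does
not vanish identically on $X$, because $X$ is irreducible. Its degree
is $\kappa+\poly_n(\lambda)\cdot2n\delta$, which is at most
$\poly_n(\lambda)\cdot\delta$. \qed

\subsection{Proof of the covering theorem (Theorem~\ref{thm:cover})}

A direct induction on dimension meets a difficulty: we have no bound on
$\delta$ for the components of a hypersurface section of $X$ in terms
of $\delta(X)$ and the degree of the section. We avoid it by choosing
subvarieties through a maximality property.

\subsubsection{Dense subvarieties}

\begin{Def}\label{def:dense}
  An irreducible variety $Y\subset Z$ is \emph{$q$-dense} if every form
  of degree at most $q$ that vanishes on $Y(g,h)$ vanishes on $Y$. Let
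  $\cW_q$ be the family of $q$-dense subvarieties of $Z$ that are
  maximal under inclusion.
\end{Def}

A point of $Z(g,h)$ is $q$-dense for every $q$. A $q$-dense variety is
also $q'$-dense for $q'\le q$.

\begin{Lem}\label{lem:dense}
  Let $q\ge d$ be an integer. Then $\cW_q$ is finite and
  $\bez_q(\cW_q)\le\bez_q(Z)$. Moreover $\delta(Y)\le q$ for every
  $Y\in\cW_q$.
\end{Lem}
\begin{proof}
  Start with the list of irreducible components of $Z$. Suppose that a
  member $X$ of the list is not $q$-dense. Choose a form $G$ of degree
  at most $q$ that vanishes on $X(g,h)$ but not on $X$, and replace $X$
  by the components of $X\cap\{G=0\}$. By B\'ezout's theorem this does
  not increase $\bez_q$ of the list. Since dimensions drop, after
  finitely many such steps all members are $q$-dense.

  At every stage, each $q$-dense $Y\subset Z$ lies in some member of
  the list. Indeed, if $Y\subset X$ then $G$ vanishes on $Y(g,h)$ and
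  hence on $Y$. So the final list contains $\cW_q$. This proves the
  first assertion.

  Now let $Y\in\cW_q$, and let $Z'$ be the zero set of all forms of
  degree at most $q$ that vanish on $Y$. Since $q\ge d$ we have
  $Y\subset Z'\subset Z$. Let $X$ be a component of $Z'$ containing
  $Y$. A form of degree at most $q$ vanishing on $X(g,h)$ vanishes on
  $Y(g,h)$, hence on $Y$, hence on $X$. So $X$ is $q$-dense, and
  maximality gives $X=Y$. Thus $\delta(Y)\le q$.
\end{proof}

\subsubsection{Conclusion}

Let $M=\poly_n(\lambda)$ be a positive integer such that the
hypersurface in Theorem~\ref{thm:it} always has degree at most
$M\delta(X)$. Put $q_i:=M^id$. Let $\cW$ consist of those members $W$
of $\cW_{q_0}\cup\cdots\cup\cW_{q_n}$ for which
$\deg W<c_ng^2\lambda^{\dim W}$. By Lemma~\ref{lem:dense},
\[
  \bez_d(\cW)\le\sum_{i=0}^n\bez_{q_i}(\cW_{q_i})
  \le\sum_{i=0}^n\bez_{q_i}(Z)\le(n+1)M^{n^2}\bez_d(Z).
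\]

It remains to show that $\cW$ covers $Z(g,h)$. Fix $x\in Z(g,h)$, and
let $m_i$ be the largest dimension of a $q_i$-dense subvariety of $Z$
through $x$. Then
\[
  n\ge m_0\ge m_1\ge\cdots\ge m_{n+1}\ge0,
\]
so $m_i=m_{i+1}$ for some $i\le n$. Let $Y\ni x$ be $q_{i+1}$-dense of
dimension $m_i$. Then $Y$ is $q_i$-dense. It is maximal among the
$q_i$-dense subvarieties, since a larger one would contain $x$ and have
larger dimension. Thus $Y\in\cW_{q_i}$, and $\delta(Y)\le q_i$ by
Lemma~\ref{lem:dense}.

Suppose that $\deg Y\ge c_ng^2\lambda^{\dim Y}$. Then $Y$ is not a
point, and Theorem~\ref{thm:it} gives a form of degree at most
$Mq_i=q_{i+1}$ that vanishes on $Y(g,h)$ but not on $Y$. This
contradicts the $q_{i+1}$-density of $Y$. Hence $Y\in\cW$.

The last two assertions of the theorem follow from $\bez_d(Z)\le d^n$.
\qed

\section{Applications in diophantine geometry}

\subsection{Proof of Theorem~\ref{thm:rational} and
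  Corollary~\ref{cor:curves}}

We use the following result of \cite{ccdn}. It is proved there for
hypersurfaces in \S3. The general case follows by the birational
projection of \S4 of that paper, which multiplies heights by at most
$\poly_n(D)$.

\begin{Thm*}[\cite{ccdn}]
  Let $X$ be as in Theorem~\ref{thm:rational}. Then $X(\Q,H)$ lies on a
  hypersurface not containing $X$, of degree at most
  $\poly_n(D)\cdot\bigl(H^{(m+1)/(mD^{1/m})}+\log H\bigr)$.
\end{Thm*}

If $D<c_n(\log H)^m$ then $\poly_n(D)$ is at most $\poly_n(\log H)$,
and this bound proves Theorem~\ref{thm:rational}. Otherwise we apply
Theorem~\ref{thm:it} with $g=1$ and $h=\log H$.

Corollary~\ref{cor:curves} follows by intersecting the curve with the
hypersurface of Theorem~\ref{thm:it} or Theorem~\ref{thm:rational}.
\qed

\subsection{Proof of Theorem~\ref{thm:eps} and Corollary~\ref{cor:sz}}

Choose $E\ge1$ with $n(n+1)E^{-1/n}\le\e/2$. Start with the cover given
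by Theorem~\ref{thm:cover} for $g=1$ and $h=\log H$. Its members have
degree $\poly_n(\log H)$.

For $m=n,n-1,\ldots,1$ in turn, replace each member of dimension $m$
and degree greater than $E$ by the components of its intersections with
the hypersurfaces of \cite[Theorem~6]{bn}. In each round the degrees
remain $\poly_n(\log H)$, the family still covers $Z(\Q,H)$, and
$\bez_d$ is multiplied by at most
\[
  \poly_n(\log H)\cdot H^{(n+1)E^{-1/n}}.
\]
After $n$ rounds all degrees are at most $E$. This proves
Theorem~\ref{thm:eps}.

For Corollary~\ref{cor:sz}, apply the theorem to the projective closure
of $\{f=0\}$. The members $W$ that meet $\C^n$ have dimension at most
$r$. By the Schwartz--Zippel bound for varieties, such a member
contains at most
\[
  \deg W\cdot(2H+1)^{\dim W}\le
  \deg W\cdot d^{\dim W}\Bigl(\frac{2H+1}d\Bigr)^r
\]
integer points of $[-H,H]^n$. Summing over $W$ gives the claim. \qed

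\subsection{Optimality}\label{sec:sharp}

\subsubsection{The dependence on the degree}

Let $\Gamma:=\{1,\ldots,d\}^n\subset\C^n\subset\P^n$ with $d$ large. It
consists of rational points of logarithmic height at most $h:=\log d$,
and it is the zero set of the $n$ forms $\prod_{a=1}^d(x_i-ax_0)$.

An irreducible variety $W$ contains at most $\deg W\cdot d^{\dim W}$
points of $\Gamma$. So any family $\cW$ covering $\Gamma$ has
$\bez_d(\cW)\ge d^n$. Theorem~\ref{thm:cover} is therefore sharp up to
a power of $\log d$ for every $Z\supset\Gamma$ cut out in degree $d$.

The forms of degree $d+1$ vanishing on $\Gamma$ embed
$\P^n\setminus\Gamma$ in a projective space. Let $1\le m<n$. By
Bertini's theorem, $n-m$ general such forms cut out an irreducible
variety $X\supset\Gamma$ of dimension $m$ and degree $(d+1)^{n-m}$.
This $X$ satisfies~\eqref{eq:threshold} with $g=1$, and
$\delta(X)\le d+1$. No nonzero form of degree less than $d$ vanishes on
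$\Gamma$. So $\delta(X)$ cannot be replaced by $\delta(X)^{1-\e}$ in
Theorem~\ref{thm:it}. For $m=1$, the factor $D\,\delta(X)$ in
Corollary~\ref{cor:curves} is at most $(d+1)^n$, while $\#\Gamma=d^n$.

\subsubsection{The threshold}

Let $X\subset\P^{m+1}$ be the image of the hyperplane
$x_0+\cdots+x_{m+1}=0$ under the coordinatewise $q$-th power. No
nontrivial diagonal transformation of $\P^{m+1}$ preserves the
hyperplane, so the map is birational onto its image and $D=q^m$.

Fix a positive integer $A$ and put $R:=q^A$. The points of the
hyperplane with $x_0=1$ and $x_1,\ldots,x_m\in\{1,\ldots,R\}$ map into
$X(1,h)$ for $h:=q\log(mR+1)$. A form of degree $j$ that does not
vanish on $X$ pulls back to a nonzero polynomial of degree at most $qj$
in $x_1,\ldots,x_m$. If the form vanishes on $X(1,h)$, it follows that
$qj\ge R$, that is $j\ge q^{A-1}$.

As $q\to\infty$ we have $D\ge h^{m-\e}$ for every fixed $\e>0$. On the
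other hand, $q^{A-1}$ exceeds any prescribed polynomial in $h$ and
$\delta(X)$ once $A$ is large enough. So $h^m$ cannot be replaced by
$h^{m-\e}$ in~\eqref{eq:threshold}.

\appendix

\section{List of notations and definitions}

\begin{center}
\begin{tabular}{|c|p{0.48\textwidth}|c|}
  \hline
  Notation & Meaning & Definition\\ \hline
  $X(g,h)$ & Points of degree $\le g$ and height $\le h$ & \S1.1\\
  $\lambda$ & The product $gh$ & \S1.5\\
  $\delta(X)$ & Degree of the equations of $X$ & Definition~\ref{def:delta}\\
  $\bez_d$ & Weighted sum of degrees & Equation~\eqref{eq:bez}\\
  $s_j$, $v_j$ & Hilbert function, vector of monomials & \S2.1, \S2.2\\
  $k$, $\kappa$ & The high and the low degree & Equation~\eqref{eq:k}, \S\ref{sec:proof-it}\\
  $j$-degenerate & & Definition~\ref{def:degenerate}\\
  $\e$-basis & & Lemma~\ref{lem:basis}\\
  $\vol(S)$ & Largest wedge of $2t$ vectors & Equation~\eqref{eq:vol}\\
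  $q$-dense, $\cW_q$ & & Definition~\ref{def:dense}\\ \hline
\end{tabular}
\end{center}

\end{document}
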